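\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\git}{/\!/}
\newcommand{\IA}{\mathit{IA}}
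\newcommand{\IC}{\mathit{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\title{An Intersection Chow Cohomology Theory for Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14C17, 14F42, 14F43, 14L24}

\begin{document}

\begin{abstract}
We construct intersection Chow groups, with integer coefficients, for every variety over a field of characteristic zero and every perversity. The construction assumes no conjectures and involves no choice of resolution or stratification. The groups carry intersection products and map multiplicatively to integral intersection cohomology. In perversity zero they give the Chow cohomology of a normal variety, and in middle perversity they give the Chow groups of any small resolution. Cycles which satisfy the Goresky--MacPherson conditions along a locally trivial stratification have classes in these groups, and in general position their product is their intersection. For GIT quotients the rational theory is self-dual and surjects onto the Chow groups. We show that no theory with products and cycle classes can have this surjectivity for all varieties unless the Lefschetz standard conjecture holds.
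\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Goresky and MacPherson \cite{GM1,GM2} discovered that cycles on a singular space can be intersected once one bounds, by a function called a perversity, the excess with which they meet the singular strata. It is an old question whether the Chow groups of a singular variety admit a similar refinement. This question motivates the work of Edidin and Satriano \cite{ES} on GIT quotients. They show that each rational operational Chow class on such a quotient has a representative satisfying a transversality condition along the stabilizer strata.

For general varieties there have been two main approaches. Corti and Hanamura \cite{CH1,CH2} seek intersection Chow groups as summands of the Chow groups of a resolution. They ask for a theory which lies between Chow cohomology and Chow homology, is a module over the former, and has an intersection pairing with values in the latter. To know that their groups are well defined one needs conjectures of Grothendieck and Murre. Unconditional constructions are known for special singularities; see for example \cite{dCM,Vai,Wil}. Friedlander and Ross \cite{FR} instead impose perversity conditions directly on algebraic cycles. Their groups are attached to a chosen stratification, and their pairings require further hypotheses on the classes being intersected.

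In this paper we construct a theory which applies to all varieties. Our guide is the fact that intersection chains form the largest subcomplex of the complex of all chains obeying a support condition. The motivic counterpart of the complex of all chains is the dualizing motive $\omega_X$. The topological support condition says that a stalk has cohomology in degrees at most $2p$. We replace it by the requirement that the stalk become \emph{very effective} after $p$ Tate twists, as the cohomology of a complete $p$-dimensional variety does. There is a universal motive with this property mapping to $\omega_X$, and its Chow groups are our intersection Chow groups. Very effective motives are closed under tensor product, which is the source of the intersection product. The role of the conjectural vanishing theorems is played by the fact that a variety carries no cycles of dimension greater than its own.

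\subsection{Statement of results}

We work over a field $k$ of characteristic zero. A \emph{variety} is a reduced, separated, pure-dimensional scheme of finite type over $k$, and $A^n(X)$ is its Chow group of codimension-$n$ cycles. We write $A^n_\cdh(X)=H^{2n}_\cdh(X,\ZZ(n))$ for the Chow cohomology of \cite{FV,Han}. Cap product gives a ring homomorphism from $A^*_\cdh(X)$ to the operational Chow ring $A^*_\op(X)$ of \cite[Chapter 17]{Ful}.

A \emph{perversity} is a function $p\colon\ZZ_{\geq0}\to\ZZ_{\geq0}$ with $p(0)=p(1)=0$ and $p(c)\leq p(c+1)\leq p(c)+1$. The \emph{middle} and \emph{top} perversities are $m(c)=\lfloor (c-1)/2\rfloor$ and $t(c)=c-1$ for $c\geq1$. When $k=\CC$, we write $\IH^*_{2p}$ for intersection cohomology with topological perversity $2p(c)$ in real codimension $2c$. There is a natural map from $\IH^*_{2m}$ to the usual middle intersection cohomology $\IH^*$.

\begin{theorem}\label{thm:main}
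To every variety $X$ and perversity $p$ there is canonically associated a graded $A^*_\cdh(X)$-module $\IA^*_p(X)$. For $p\leq q$ there are maps
\[
A^*_\cdh(X)\longrightarrow\IA^*_p(X)\longrightarrow\IA^*_q(X)\longrightarrow A^*(X),
\]
which are isomorphisms if $X$ is smooth. These groups have the following properties.
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item\label{main:prod} For perversities with $p+q\leq r$ there are commutative and associative products
\[
\IA^n_p(X)\otimes\IA^{n'}_q(X)\longrightarrow\IA^{n+n'}_r(X),
\]
which restrict to the intersection product on the smooth locus.
\item\label{main:pull} Flat morphisms induce pullbacks which respect products. Pullback to an affine space bundle is an isomorphism.
\item\label{main:zero} If $X$ is normal, then $A^*_\cdh(X)\to\IA^*_0(X)$ is an isomorphism of rings.
\item\label{main:cl} If $k=\CC$, there are cycle class maps $\IA^n_p(X)\to\IH^{2n}_{2p}(X,\ZZ)$. They respect products and are compatible with the cycle class map on $A^*(X)$.
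\item\label{main:small} Let $f\colon Y\to X$ be a small proper birational morphism which is finite on the singular locus of $Y$. Then $\IA^*_m(Y)\simeq\IA^*_m(X)$.
\item\label{main:cone} If $X$ is the affine cone over a smooth projective variety, with vertex $o$, then $\IA^n_p(X)=A^n(X\smallsetminus o)$ for $n\leq p(\dim X)$, and $\IA^n_p(X)=0$ for $n>p(\dim X)$.
\end{enumerate}
\end{theorem}

We call $\IA^*(X)=\IA^*_m(X)$ the \emph{intersection Chow group} of $X$. Since $m+m\leq t$, we obtain the following.

\begin{corollary}\label{cor:middle}
Every variety $X$ has a symmetric pairing $\IA^n(X)\otimes\IA^{n'}(X)\to A^{n+n'}(X)$, which over $\CC$ lifts the Goresky--MacPherson pairing. If $Y\to X$ is a small resolution, then $\IA^*(X)\simeq A^*(Y)$. The groups $\IA^*$ are unchanged by flips and flops of terminal threefolds.
\end{corollary}

The product has a geometric meaning. Call a stratification of $X$ by smooth connected subvarieties \emph{locally trivial} if, Nisnevich locally near each point of a stratum $S$, there is a smooth morphism from $X$ to a variety under which $S$ is the preimage of a closed point. Varieties with isolated singularities, toric varieties and Schubert varieties have such stratifications. A cycle of codimension $n$ with support $Z$ is \emph{$p$-allowable} if every stratum satisfies
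\begin{equation}\label{eq:allow}
\codim_S(Z\cap S)\geq n-p(\codim_XS).
\end{equation}

\begin{theorem}\label{thm:cycles}
Let $X$ have a locally trivial stratification. Every $p$-allowable cycle $\alpha$ has a canonical class $[\alpha]\in\IA^*_p(X)$ lifting its class in $A^*(X)$, and $[\alpha]$ is unchanged by $p$-allowable rational equivalences. Suppose that $\beta$ is $q$-allowable, that $p+q\leq r$, and that $\alpha$ and $\beta$ meet properly within each stratum. Then
\[
[\alpha]\cdot[\beta]=[\alpha\cdot\beta]\quad\text{in }\IA^*_r(X),
\]
where $\alpha\cdot\beta$ is the closure of the intersection cycle on the smooth locus. With $\QQ$-coefficients, local triviality in the \'etale topology suffices.
\end{theorem}

In Section \ref{sec:cycles} we prove a version for arbitrary varieties. Luna's stratification of a GIT quotient is \'etale locally trivial \cite{Lun}, so Theorems \ref{thm:main}(\ref{main:zero}) and \ref{thm:cycles} give a result in the direction opposite to \cite[Theorem 1.1]{ES}.

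\begin{corollary}
Let $X=Z\git G$ be a good quotient of a smooth complex variety by a reductive group. Every cycle which meets the Luna strata properly determines a class in $A^*_\cdh(X)_\QQ$, and hence in $A^*_\op(X)_\QQ$. If two such cycles meet properly within each stratum, the product of their classes is the class of their intersection.
\end{corollary}

For the spaces considered in \cite{ES}, the general construction also has the further properties expected by Corti and Hanamura.

\begin{theorem}\label{thm:git}
Let $X$ be a complex variety which is the good moduli space of a smooth Artin stack of finite type with affine diagonal.
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item\label{git:pure} $\IA^*(X)_\QQ$ is a direct summand of $A^*(Y)_\QQ$ for every resolution $Y\to X$, and it surjects onto $A^*(X)_\QQ$. If $X$ is complete, it is the Chow group of a self-dual Chow motive with cohomology $\IH^*(X,\QQ)$.
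\item\label{git:move} If $X=Z\git G$ is a quasi-projective good quotient of a smooth variety and has isolated singularities, then $\IA^*(X)_\QQ$ is spanned by classes of $m$-allowable cycles.
\end{enumerate}
\end{theorem}

For general $X$ the map $\IA^*(X)_\QQ\to A^*(X)_\QQ$ is not surjective (Example \ref{ex:mumford}). So our groups are not always the ones conjectured in \cite{CH1}, and we do not prove a motivic decomposition theorem. The last theorem shows that this limitation cannot be removed without proving a standard conjecture.

\begin{theorem}\label{thm:sharp}
Suppose that every complex projective variety $X$ is assigned $\QQ$-vector spaces $I^n(X)$ with maps to $A^n(X)_\QQ$ and $\IH^{2n}(X,\QQ)$, pairings $I^n(X)\otimes I^{n'}(X)\to A^{n+n'}(X)_\QQ$, and pullbacks along projections $T\times X\to X$ with $T$ smooth and projective. Suppose these are compatible with the corresponding operations in topology. If $I^*(X)\to A^*(X)_\QQ$ is always surjective, then the Lefschetz standard conjecture holds for all smooth complex projective varieties.
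\end{theorem}

\begin{remark}
Several of our tools have precedents. S.~Morel \cite{Mor} obtained intersection complexes from truncations other than the cohomological one. Ayoub and Zucker \cite{AZ} and Vaish \cite{Vai} constructed motivic versions of her truncations in low weights. Vaish, and Bondarko and D\'eglise \cite{BD}, build $t$-structures from conditions at points. Very effective objects were introduced by Spitzweck and {\O}stv{\ae}r \cite{SO}; see also \cite{Bac}. What is new here is the use of very effective covers, varying according to a perversity, as a substitute for Deligne's truncations.
\end{remark}

\section{Background results}\label{sec:background}

Throughout, $X$ is a variety of dimension $d$ with structure map $a$ and smooth locus $X_\sm$. Points are not assumed to be closed, and $c(x)=\dim\mathcal O_{X,x}$. The coefficient ring $\Lambda$ is $\ZZ$ or $\QQ$.

\subsection{Motives over a base}

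For a Noetherian $k$-scheme $S$ of finite dimension, let $\DM(S)$ be the stable $\infty$-category of cdh motives with coefficients in $\Lambda$ \cite{CD1}. We write $\one$ for its unit, $M(U)$ for the motive of a smooth $S$-scheme $U$, and $M\tw n=M(n)[2n]$. For a closed subset $i\colon Z\to X$ we put $\one_Z=i_*\one$. The \emph{costalk} of $N\in\DM(X)$ at $x$ is $x^!N=x^*i^!N\in\DM(k(x))$, where $i$ is the inclusion of the closure of $x$. We use the following facts from \cite{CD1} and \cite[\S4.3]{CD2}.

\begin{enumerate}[label=(M\arabic*)]
\item The six operations exist and satisfy base change, localization and homotopy invariance. If $f$ is smooth of relative dimension $e$, then $f^!=f^*\tw e$. The objects $M(U)\tw n$ are compact generators, and on varieties the six operations preserve compact objects.
\item (Continuity.) If $S=\lim S_\alpha$ with affine transition maps and $M$ is compact, then $\Hom(M_S,N_S)=\varinjlim\Hom(M_{S_\alpha},N_{S_\alpha})$. Costalks at $x$ may be computed on $\Spec\mathcal O_{X,x}$. A motive all of whose stalks $x^*N$ vanish is zero.
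\item $\Hom(\one_X,\one_X(n)[i])=H^i_\cdh(X,\Lambda(n))$. If $g\colon F\to\Spec K$ is separated of finite type over a field, then $\Hom(\one\tw r[i],g^!\one)$ is Bloch's higher Chow group $CH_r(F,i)\otimes\Lambda$. In particular it vanishes for all $i$ if $r>\dim F$.
\end{enumerate}

We normalize the dualizing motive by $\omega_X=a^!\one\tw{-d}$. Then $\omega_X=\one$ on $X_\sm$, and
\begin{equation}\label{eq:omega}
\Hom(\one_Z,\omega_X\tw n)=A_{d-n}(Z)\otimes\Lambda,\qquad x^!\omega_X=\one\tw{-c(x)}.
\end{equation}
If $f\colon Y\to X$ is smooth, then $f^*\omega_X=\omega_Y$. For $y\in Y$ with image $x$, the closure of $y$ is generically smooth over that of $x$. Base change and relative purity therefore give
\begin{equation}\label{eq:purity}
y^!f^*N\simeq(x^!N)_{k(y)}\tw{c(x)-c(y)}.
\end{equation}

The next lemma and its proof go back to Springer \cite{Spr}.

\begin{lemma}\label{lem:contract}
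Let $X$ be the spectrum of a non-negatively graded algebra with $k$ in degree zero, and let $o$ be the vertex. Suppose the pullbacks of $M\in\DM(X)$ under the action and the projection $\GG_m\times X\to X$ are isomorphic. Then $a_*M\to o^*M$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of $X\smallsetminus o$ and put $N=j_!j^*M$. We must show that $a_*N=0$. Let $\mu\colon\AA^1\times X\to X$ extend the action. Then $\mu^*N$ vanishes on $0\times X$, so it is the extension by zero of $\mathrm{pr}^*N|_{\GG_m\times X}$ and maps to $\mathrm{pr}^*N$. Consider the composite
\[
a_*N\longrightarrow(a\mu)_*\mu^*N\longrightarrow(a\,\mathrm{pr})_*\mathrm{pr}^*N\simeq a_*N.
\]
By homotopy invariance it can be computed by restricting to $0\times X$ or to $1\times X$. So it is both zero and an isomorphism.
\end{proof}

\subsection{Very effective motives over a field}

For a field $K\supseteq k$, let $\V_n=\V_n(K)$ be the smallest subcategory of $\DM(K)$ which contains $M(U)\tw{-n}$ for all smooth $U$ and is closed under colimits and extensions. Let $\W_n$ consist of the $N$ such that
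\[
\Hom(M(U)\tw{-n}[i],N)=0\quad\text{for all smooth $U$ and all $i\geq0$.}
\]
By \cite[Proposition 1.4.4.11]{Lur}, $\V_n$ is the connective part of a $t$-structure. Thus $\Hom(\V_n,\W_n)=0$, and every $N$ lies in a unique triangle $\tau_nN\to N\to\sigma_nN$ with $\tau_nN\in\V_n$ and $\sigma_nN\in\W_n$. The class $\W_n$ is closed under extensions, summands and the shift $[-1]$.

\begin{lemma}\label{lem:field}
The following hold.
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item\label{f:tensor} $\V_n\otimes\V_{n'}\subseteq\V_{n+n'}$ and $\W_n\tw{-e}=\W_{n+e}$. Moreover $\V_n\subseteq\V_{n+1}$ and $\W_{n+1}\subseteq\W_n$.
\item\label{f:ext} Pullback along a finitely generated field extension, and pushforward along a finite one, preserve $\V_n$ and $\W_n$. If $\Lambda=\QQ$, membership in $\W_n$ can be checked after a finite extension.
\item\label{f:dim} Let $g\colon F\to\Spec K$ be separated of finite type with $\dim F\leq e$. Then $g_!\one\in\V_e$. If $n<c-e$, every shift of $g_*g^!\one\tw{-c}$ lies in $\W_n$.
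\item\label{f:van} If $M\in\V_{n-1}$, then $\Hom(\one\tw{-n},M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (\ref{f:tensor}) follows from $M(U)\otimes M(U')=M(U\times U')$ and from the fact that $M(U)\tw1$ is a summand of $M(U\times\PP^1)$.

(\ref{f:ext}) Pullback preserves the generators of $\V_n$. It preserves $\W_n$ by (M2), since a smooth scheme over the extension is a limit of smooth $K$-schemes. A finite extension $g$ is \'etale, so $g_*$ is both left and right adjoint to $g^*$, and hence preserves both classes. If $\Lambda=\QQ$, then $N$ is a summand of $g_*g^*N$.

(\ref{f:dim}) If $F$ is smooth of pure dimension $e'$, then $g_!\one=M(F)\tw{-e'}$. In general $g_!\one$ is an iterated extension of such objects with $e'\leq e$. For $U$ smooth and connected, (M1) and (M3) give
\[
\Hom(M(U)\tw{-n}[i],g_*g^!\one\tw{-c})=CH_{c-n+\dim U}(F\times U,i)\otimes\Lambda,
\]
which vanishes for all $i$ when $c-n>e$.

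(\ref{f:van}) The class of $M$ with $\Hom(\one[i],M\tw n)=0$ for all $i\leq0$ is closed under colimits and extensions. For $M=M(U)\tw{1-n}$ this group is a summand of the Suslin homology group $H_{i-1}(U\times\GG_m)$, which is zero.
\end{proof}

\section{Intersection motives and intersection Chow groups}\label{sec:def}

Fix a perversity $p$ and write $p(x)=p(c(x))$. Define full subcategories of $\DM(X)$ by
\[
\V_p(X)=\{M: x^*M\in\V_{p(x)}\text{ for all }x\},\qquad
\W_p(X)=\{N: x^!N\in\W_{p(x)}\text{ for all }x\}.
\]
We first show that they form a $t$-structure. For $p=0$ the argument is close to that of \cite[Appendix B]{BH}.

\begin{lemma}\label{lem:orth}
Let $M,N\in\DM(X)$ with $M$ compact. If $\Hom(x^*M,x^!N)=0$ for all $x$, then $\Hom(M,N)=0$.
\end{lemma}

\begin{proof}
We show by Noetherian induction that $\Hom(i^*M,i^!N)=0$ for every closed subset $i\colon Z\to X$. By hypothesis a morphism $\phi\colon i^*M\to i^!N$ vanishes at the generic points of $Z$. By (M2) it vanishes outside a proper closed subset $i'\colon Z'\to X$ of $Z$. By localization $\phi$ then comes from $\Hom(i'^*M,i'^!N)=0$.
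\end{proof}

\begin{proposition}\label{prop:t}
The category $\V_p(X)$ is generated under colimits and extensions by the objects
\begin{equation}\label{eq:gen}
\iota_!M(U)\tw{-p(w)},
\end{equation}
where $\iota\colon W\to X$ is an integral locally closed subscheme with generic point $w$ and $U$ is smooth over $W$. We have $\Hom(\V_p(X),\W_p(X))=0$, and every $N\in\DM(X)$ lies in a unique triangle $\tau_pN\to N\to\sigma_pN$ with $\tau_pN\in\V_p(X)$ and $\sigma_pN\in\W_p(X)$.
\end{proposition}

\begin{proof}
Let $\V'$ be the category generated by the objects \eqref{eq:gen}, and let $\W'$ be its right orthogonal. By \cite[Proposition 1.4.4.11]{Lur} it is enough to show that $\V'=\V_p(X)$ and $\W'=\W_p(X)$.

Since $p(w)\leq p(x)$ for $x\in W$, we have $\V'\subseteq\V_p(X)$. The generators are compact, so Lemma \ref{lem:orth}, applied to their non-negative shifts, gives $\W_p(X)\subseteq\W'$. A smooth $k(w)$-scheme spreads out to a smooth $W$-scheme $U$ for $W$ small. By (M2),
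\[
\Hom(M(U_w)\tw{-p(w)}[i],w^!N)=\varinjlim_W\Hom(\iota_!M(U)\tw{-p(w)}[i],N).
\]
Hence $\W'\subseteq\W_p(X)$.

Now let $M\in\V_p(X)$, and form the triangle $M'\to M\to N$ with $M'\in\V'$ and $N\in\W'$. Then $N$ lies in both $\V_p(X)$ and $\W_p(X)$. We prove that $x^*N=0$ by induction on $c(x)$. By the inductive hypothesis and (M2), $N$ vanishes on the punctured spectrum of $\mathcal O_{X,x}$. So $x^*N\simeq x^!N$ lies in $\V_{p(x)}\cap\W_{p(x)}=0$. Thus $N=0$ and $M\in\V'$.
\end{proof}

\begin{definition}
The \emph{intersection motive} and the \emph{intersection Chow groups} of $X$ of perversity $p$ are
\[
\IC^p_X=\tau_p\,\omega_X,\qquad\IA^n_p(X)=\Hom(\one,\IC^p_X\tw n).
\]
We put $C^p_X=\sigma_p\,\omega_X$ and $\IC_X=\IC^m_X$.
\end{definition}

The construction commutes with restriction to open subsets. It also commutes with tensoring with $\QQ$, because both classes are closed under filtered colimits. Since $\one\in\V_0(X)\subseteq\V_p(X)\subseteq\V_q(X)$ for $p\leq q$, the fundamental class factors uniquely as
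\[
\one\longrightarrow\IC^p_X\longrightarrow\IC^q_X\longrightarrow\omega_X,
\]
and these maps are isomorphisms over $X_\sm$. They induce the maps in Theorem \ref{thm:main}. The ring $A^*_\cdh(X)$ acts by composition.

All our constructions rest on the following extension property.

\begin{lemma}\label{lem:extend}
Let $U\subseteq X$ be dense and open, and let $M\in\V_p(X)$. Then restriction gives bijections
\[
\Hom(M,\IC^p_X)=\Hom(M,\omega_X)\xrightarrow{\ \sim\ }\Hom(M|_U,\omega_U)=\Hom(M|_U,\IC^p_U).
\]
\end{lemma}

\begin{proof}
The equalities are the universal property of $\tau_p$. Let $i$ be the inclusion of $X\smallsetminus U$. For $x\notin U$ we have $p(x)<c(x)$. By \eqref{eq:omega} and Lemma \ref{lem:field}(\ref{f:dim}), every shift of $x^!\omega_X$ therefore lies in $\W_{p(x)}$. So every shift of $i_*i^!\omega_X$ lies in $\W_p(X)$, and the lemma follows from the localization sequence.
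\end{proof}

In particular $\IC^p_X$ is characterized by the analogue of Deligne's axioms \cite{GM2}.

\begin{proposition}\label{prop:axioms}
Let $U\subseteq X$ be dense and open, and let $M\in\DM(X)$. An isomorphism $M|_U\simeq\IC^p_U$ extends to an isomorphism $M\simeq\IC^p_X$ if and only if
\[
x^*M\in\V_{p(x)}\quad\text{and}\quad x^!M[1]\in\W_{p(x)}\qquad\text{for all }x\notin U.
\]
\end{proposition}

\begin{proof}
The first condition is necessary, so assume it. Lemma \ref{lem:extend} gives a map $M\to\omega_X$; let $C$ be its cofiber. This map identifies $M$ with $\IC^p_X$ if and only if $x^!C\in\W_{p(x)}$ for $x\notin U$. There is a triangle $x^!\omega_X\to x^!C\to x^!M[1]$, and all shifts of its first term lie in $\W_{p(x)}$. So the second term lies in $\W_{p(x)}$ if and only if the third does.
\end{proof}

\begin{corollary}\label{cor:deligne}
Let $d>0$, let $o\in X$ be a closed point with complement $j\colon U\to X$, and put $N=o^*j_*\IC^p_U$. Then $\IC^p_X$ is the fiber of $j_*\IC^p_U\to o_*\sigma_{p(d)}N$. Thus $o^*\IC^p_X=\tau_{p(d)}N$ and $o^!\IC^p_X[1]=\sigma_{p(d)}N$.
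\end{corollary}

\begin{proof}
The fiber has the stated stalk and costalk because $o^!j_*=0$. Apply Proposition \ref{prop:axioms}.
\end{proof}

\section{Products, cycle classes and small maps}\label{sec:main}

\subsection{Products and pullbacks: proof of Theorem \ref{thm:main}(\ref{main:prod}) and (\ref{main:pull})}\label{sub:prod}

Stalks commute with tensor products, so Lemma \ref{lem:field}(\ref{f:tensor}) shows that $\IC^p_X\otimes\IC^q_X\in\V_r(X)$. By Lemma \ref{lem:extend}, the multiplication $\one\otimes\one\to\one$ on $X_\sm$ extends uniquely to a morphism
\begin{equation}\label{eq:product}
\IC^p_X\otimes\IC^q_X\longrightarrow\IC^r_X.
\end{equation}
This defines the product. Commutativity, associativity, unitality and compatibility with change of perversity each assert that two morphisms are equal. In each case the target is some $\IC^s_X$, the source lies in $\V_s(X)$, and the two morphisms agree on $X_\sm$. So they are equal by Lemma \ref{lem:extend}.

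Let $f\colon Y\to X$ be flat. Then $c(f(y))\leq c(y)$ for all $y$, so $f^*\IC^p_X\in\V_p(Y)$. The identity of $\one$ on the dense open set $Y_\sm\cap f^{-1}(X_\sm)$ extends uniquely to
\begin{equation}\label{eq:pull}
f^*\IC^p_X\longrightarrow\IC^p_Y.
\end{equation}
By uniqueness these maps are compatible with composition and with \eqref{eq:product}. This defines the pullback.

We claim that \eqref{eq:pull} is an isomorphism if $f$ is smooth. Let $x=f(y)$ and $e=c(y)-c(x)$. By \eqref{eq:purity} and Lemma \ref{lem:field},
\begin{equation}\label{eq:better}
y^!f^*C^p_X\in\W_{p(x)+e}.
\end{equation}
Since $p(y)\leq p(x)+e$, it follows that $f^*C^p_X\in\W_p(Y)$. So $f^*$ carries the triangle defining $\IC^p_X$ to the one defining $\IC^p_Y$, which proves the claim. The assertion about affine space bundles now follows from homotopy invariance. \qed

\subsection{Perversity zero: proof of Theorem \ref{thm:main}(\ref{main:zero})}

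We first note that $H^1_\cdh(X',\ZZ)=0$ for a normal variety $X'$. Indeed, a resolution $g\colon Y\to X'$ is proper with geometrically connected fibers, so every base change of $g$ is a bijection on connected components. Thus $g_*\ZZ=\ZZ$ on the big cdh site, and $H^1_\cdh(X',\ZZ)$ injects into $H^1_\cdh(Y,\ZZ)=0$. If $Z\subset X'$ is closed and nowhere dense, then $X'$ and $X'\smallsetminus Z$ have the same connected components. Hence
\begin{equation}\label{eq:normal}
H^i_{\cdh,Z}(X',\ZZ)=0\quad\text{for }i\leq1.
\end{equation}

Let $X$ be normal. We apply Proposition \ref{prop:axioms} to $M=\one$ and $U=X_\sm$. We must check that $\Hom(M(T),x^!\one[i])=0$ for $x\notin U$, $i\leq1$ and $T$ smooth over $k(x)$. By Mayer--Vietoris this is Zariski local on $T$, so we may assume that $T$ is the fiber over $x$ of a smooth morphism $X'\to X$. By (M2) and (M3), the group is then a colimit of groups \eqref{eq:normal}, taken over the preimages in $X'$ of neighborhoods of $x$. So $\one\simeq\IC^0_X$, and under this isomorphism \eqref{eq:product} is the multiplication of $\one$. \qed

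\subsection{The cycle class map: proof of Theorem \ref{thm:main}(\ref{main:cl})}\label{sub:cl}

Let $R\colon\DM(X)\to D(X(\CC),\Lambda)$ be the Betti realization. It is monoidal, preserves colimits, and commutes with the six operations on compact objects \cite{Ayo}. Let $P$ be Deligne's sheaf for a topological perversity $\bar p$ with $\bar p(2c)\geq2p(c)$, normalized so that $P=\Lambda$ on $X_\sm$. We also allow $P=R(\omega_X)$. For any Whitney stratification, and any stratum $i_S\colon S\to X$ of complex codimension $c>0$, the complex $i_S^!P$ lies in degrees $\geq2p(c)+2$ \cite{GM2}.

Let $i$ be the inclusion of the singular locus. We claim that the space of maps from $R(M)$ to $i_*i^!P[1]$ is contractible for every $M\in\V_p(X)$. This condition on $M$ is closed under colimits and extensions, so we may assume that $M$ is one of the generators \eqref{eq:gen}. Then $R(M)$ is the extension by zero of a complex on $W$ in degrees $\leq2p(w)$. Choose a Whitney stratification in which $W$ and the singular locus are unions of strata. On a singular stratum $S$ of codimension $c$, the complex $i_S^*R(M)$ lies in degrees $\leq2p(c)$ and $i_S^!P[1]$ lies in degrees $>2p(c)$. The claim follows by induction over the strata.

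Consequently, a morphism $R(M)\to P$ is the same as a morphism $R(M)|_{X_\sm}\to\Lambda$. Taking $M=\IC^p_X$ gives a canonical morphism
\begin{equation}\label{eq:real}
R(\IC^p_X)\longrightarrow P,
\end{equation}
and hence the cycle class map. The Goresky--MacPherson product is induced by a morphism of Deligne sheaves extending the multiplication on $X_\sm$. Uniqueness for $M=\IC^p_X\otimes\IC^q_X$ therefore shows that the cycle class map respects products. Uniqueness for $P=R(\omega_X)$ shows that it is compatible with the cycle class map on $A^*(X)$. \qed

\subsection{Small maps: proof of Theorem \ref{thm:main}(\ref{main:small})}

Let $U\subseteq X$ be a dense open set over which $f$ is an isomorphism. We verify the conditions of Proposition \ref{prop:axioms} for $M=f_*\IC_Y$. Fix $x\notin U$ and put $c=c(x)$. Smallness means that $2\dim f^{-1}(x)<c$, that is, $\dim f^{-1}(x)\leq m(c)$.

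The fiber $f^{-1}(x)$ is the union of the open set $F=f^{-1}(x)\cap Y_\sm$ and finitely many closed points $y_i$. Each $y_i$ is finite over $x$, so $c(y_i)=c$. Let $g\colon F\to x$ and $g_i\colon y_i\to x$ be the projections. By proper base change and localization, $x^*M$ is an extension of the objects
\[
g_!\one\quad\text{and}\quad g_{i*}\,y_i^*\IC_Y.
\]
These lie in $\V_{m(c)}$ by Lemma \ref{lem:field}(\ref{f:ext}) and (\ref{f:dim}). Similarly, since $\IC_Y=\omega_Y$ on $Y_\sm$, the object $x^!M[1]$ is an extension of
\[
g_*g^!\one\tw{-c}[1]\quad\text{and}\quad g_{i*}\,y_i^!\IC_Y[1].
\]
The first lies in $\W_{m(c)}$ because $m(c)<c-m(c)$. The others do by Proposition \ref{prop:axioms} for $Y$ and Lemma \ref{lem:field}(\ref{f:ext}). Hence $f_*\IC_Y\simeq\IC_X$. \qed

\medskip
The two contractions in a flip or flop of terminal threefolds are small, and terminal threefold singularities are isolated. So this also proves Corollary \ref{cor:middle}.

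\subsection{Cones and isolated singularities: proof of Theorem \ref{thm:main}(\ref{main:cone})}

We use the notation of Corollary \ref{cor:deligne}. By Lemma \ref{lem:contract} we have $a_*j_*\one\simeq N$, so $a_*\IC^p_X\simeq\tau_{p(d)}N$. Therefore $\IA^n_p(X)=\Hom(\one\tw{-n},\tau_{p(d)}N)$. If $n\leq p(d)$, then $\one\tw{-n}\in\V_{p(d)}$, and this group is $\Hom(\one\tw{-n},N)=A^n(X\smallsetminus o)$. If $n>p(d)$, it vanishes by Lemma \ref{lem:field}(\ref{f:van}). \qed

\medskip
The familiar description of the intersection cohomology of a space with isolated singularities has the following counterpart.

\begin{proposition}\label{prop:isolated}
Let $X$ have isolated singularities. For $n\leq p(d)$ the map $\IA^n_p(X)\to A^n(X)$ is an isomorphism. For $n>p(d)$ the map $A^n_\cdh(X)\to\IA^n_p(X)$ is surjective.
\end{proposition}

\begin{proof}
The motive $C^p_X$ is a sum of objects of $\W_{p(d)}$ supported at the singular points, which gives the first statement. Let $j$ be the inclusion of $X_\sm$. The cofiber of $j_!\one\to\IC^p_X$ is a sum of objects of $\V_{p(d)}$ supported at the singular points. For $n>p(d)$, Lemma \ref{lem:field}(\ref{f:van}) shows that $\Hom(\one,j_!\one\tw n)\to\IA^n_p(X)$ is surjective. This map factors through $A^n_\cdh(X)$.
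\end{proof}

\begin{example}\label{ex:mumford}
Let $X$ be the affine cone over a smooth complex projective surface $E$ with $p_g(E)>0$ and hyperplane class $h$. Then $\IA^2(X)=0$, since $m(3)=1$. On the other hand, $A^2(X)=A^2(E)/hA^1(E)$ is not torsion, by Mumford's theorem \cite{Mum}.
\end{example}

\section{Allowable cycles}\label{sec:cycles}

We formulate allowability without reference to a stratification, so that it applies to every variety.

\begin{definition}\label{def:allow}
A closed subset $Z\subseteq X$ is \emph{$(n,p)$-allowable} if for each $z\in Z$ there are an \'etale morphism $X'\to X$, a point $z'$ over $z$ with $k(z')=k(z)$, and a smooth morphism of varieties $h\colon X'\to X_0$, such that
\[
n\leq p(c_0)+c(z)-c_0,\qquad\text{where }c_0=c(h(z')).
\]
If $\Lambda=\QQ$ we drop the condition on $k(z')$.
\end{definition}

Such a set has codimension at least $n$. If $c(z)=n$, then $c_0=0$, so $z\in X_\sm$. Thus $A_{d-n}(Z)$ is free on the components of codimension $n$, and it is unchanged by restriction to $X_\sm$.

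\begin{proposition}\label{prop:support}
If $Z$ is $(n,p)$-allowable, then $\Hom(\one_Z,\IC^p_X\tw n)\to A_{d-n}(Z)\otimes\Lambda$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $z\in Z$. By \S\ref{sub:prod}, the pullbacks of $C^p_X$ and $C^p_{X_0}$ to $X'$ are both $C^p_{X'}$. So \eqref{eq:better}, applied to $h$, gives
\[
z^!C^p_X\in\W_{p(c_0)+c(z)-c_0}\subseteq\W_n.
\]
If $k(z')\neq k(z)$, we use Lemma \ref{lem:field}(\ref{f:ext}) here. By Lemma \ref{lem:orth}, $\Hom(\one_Z\tw{-n}[i],C^p_X)=0$ for $i=0,1$. Now use the triangle defining $\IC^p_X$, together with \eqref{eq:omega}.
\end{proof}

Composing with $\one\to\one_Z$, we attach a class $[\alpha]\in\IA^n_p(X)$ to every codimension-$n$ cycle $\alpha$ with $(n,p)$-allowable support.

\begin{example}
Let $X$ be any variety. Let $\Gamma$ be a codimension-$n$ cycle on $X\times\AA^n$ whose fiber over each $x\in X$ has dimension at most $p(x)$. Such cycles are of the kind called generalized cocycles in \cite{FR}. Taking $h$ to be the projection to $X$, we see that the support of $\Gamma$ is $(n,p)$-allowable. So $\Gamma$ defines a class in $\IA^n_p(X\times\AA^n)=\IA^n_p(X)$.
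\end{example}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Let $Z$ satisfy \eqref{eq:allow}, and let $z\in Z\cap S$. Local triviality provides a morphism $h$ with $c_0=\codim_XS$. Then $c(z)-c_0\geq\codim_S(Z\cap S)\geq n-p(c_0)$. So $Z$ is $(n,p)$-allowable, and $[\alpha]$ is defined.

A $p$-allowable rational equivalence is a $p$-allowable cycle $\Gamma$ on $X\times\AA^1$ whose support has fibers $Z_0$ and $Z_1$, over $0$ and $1$, satisfying \eqref{eq:allow}. Let $\Gamma_i$ be the closure of the intersection of $\Gamma$ with $X_\sm\times\{i\}$. Since $\IC^p_{X\times\AA^1}=\mathrm{pr}^*\IC^p_X$, we may restrict the class of $\Gamma$, with its support, to $X\times\{i\}$. The result lies in $\Hom(\one_{Z_i},\IC^p_X\tw n)$. By Proposition \ref{prop:support} it is determined by its restriction to $X_\sm$, so it is the class of $\Gamma_i$. By homotopy invariance $[\Gamma_0]=[\Gamma_1]$.

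Finally, let $\alpha$ and $\beta$ have supports $Z$ and $Z'$ and codimensions $n$ and $n'$. By \eqref{eq:product} their product lifts to $\Hom(\one_{Z\cap Z'},\IC^r_X\tw{n+n'})$. Since they meet properly within each stratum, $Z\cap Z'$ is $(n+n',r)$-allowable. So the lift is again determined by its restriction to $X_\sm$, where it is the usual intersection cycle.
\end{proof}

\section{Applications to good moduli spaces}\label{sec:git}

In this section $k=\CC$ and $\Lambda=\QQ$. We write $P$ for the middle perversity Deligne sheaf and $D=\underline{\Hom}(-,\omega_X)$.

We use the Chow weight structure on compact motives \cite{Bon,Heb}. The functors $f^*$ and $f_!$ preserve weights $\leq0$, the functors $f^!$ and $f_*$ preserve weights $\geq0$, and $D$ exchanges the two conditions. The twist $\tw1$ preserves weights and $[1]$ raises them by one. There are no nonzero morphisms from weights $\leq0$ to weights $\geq1$. Having weights $\leq0$ (resp.\ $\geq0$) can be checked on the $*$-restrictions (resp.\ $!$-restrictions) to strata. Over a point, the objects of weight zero are the Chow motives.

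\begin{definition}
A variety $X$ is \emph{pure} if the following hold:
\begin{enumerate}[label=(\roman*)]
\item $\IC_X$ is compact of weight zero, and the cofiber of $\one\to\IC_X$ has weights $\leq0$;
\item the morphism $\IC_X\to D(\IC_X)$ given by the product is an isomorphism;
\item the morphism $R(\IC_X)\to P$ of \eqref{eq:real} is an isomorphism.
\end{enumerate}
\end{definition}

Since $\IC$ commutes with smooth pullback, a variety which is smooth over a pure variety is pure. Purity also descends along an \'etale cover $X'\to X$. This is clear for (ii) and (iii). For (i), stratify $X$ so that each stratum has a finite \'etale cover mapping to $X'$, and use that a motive is a summand of the pushforward of its pullback to such a cover.

\begin{lemma}\label{lem:summand}
Let $X$ be pure, and let $g\colon Y\to X$ be proper and surjective, with $\one_Y$ of weight zero. Then $\one\to\IC_X$ factors as $\one\to g_*\one\to\IC_X$, where the second map is a split surjection.
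\end{lemma}

\begin{proof}
Over some dense open $U\subseteq X_\sm$, the map $g$ has a finite \'etale multisection, so $\one\to g_*\one$ has a retraction there. If $M$ and $N$ have weight zero, then every morphism $M|_U\to N|_U$ extends to $X$, because the obstruction lies in $\Hom(i^*M,i^!N[1])=0$, where $i$ is the inclusion of $X\smallsetminus U$. We obtain morphisms $\IC_X\to g_*\one\to\IC_X$. The required identities hold on $U$, and so on $X$ by Lemma \ref{lem:extend}.
\end{proof}

\subsection{The local model}

The idea of approximating a good moduli space morphism by a proper one was used by Kinjo \cite{Kin}. We need the following form of it.

\begin{lemma}\label{lem:model}
Let $V$ be a representation of a connected reductive group $G$. There is a smooth projective $G$-variety $F$ with an ample linearization such that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item every semistable point of $V\times F$ is properly stable, and $(V\times F)^{ss}\to V$ is surjective;
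\item the quotient $Y=(V\times F)^{ss}/G$ satisfies $\dim_\QQ A^*(Y)_\QQ<\infty$.
\end{enumerate}
In particular $Y$ has finite quotient singularities, and $g\colon Y\to V\git G$ is projective, surjective, and equivariant for the scaling action of $\GG_m$.
\end{lemma}

\begin{proof}
Embed $G$ in $SL_N$ and let $H$ be the space of $N\times N$ matrices, so that $\PP(H)$ has properly stable points. Fix a maximal torus and Borel subgroup $T\subseteq B$. Put $F=\PP(H)\times G/B$, polarized by $\mathcal O(1)$ and a small strictly dominant rational weight $\chi$.

To a point $(v,y,b)$ attach the Minkowski sum of the cone spanned by the weights of $v$, the weight polytope of $y$, and the weight polytope of $b$. The point is $T$-semistable if and only if this polyhedron contains $0$, and properly $T$-stable if and only if $0$ is in its interior. The polytope of $b$ has its vertices among the Weyl translates $w\chi$, and its edges are parallel to roots. So a face of the polyhedron of less than full dimension has affine span $\mu+w\chi+L$. Here $\mu$ is a weight of $H$, and $L$ is a proper subspace spanned by roots, weights of $V$ and differences of weights of $H$. There are finitely many triples $(\mu,w,L)$, so for general $\chi$ no such face contains $0$. By the Hilbert--Mumford criterion, every $G$-semistable point is then properly stable. Since $\chi$ is small, $(v,y,b)$ is properly stable whenever $y$ is. This proves (a).

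By \cite[Theorem 3]{EG} we have $A^*(Y)_\QQ=A^*_G((V\times F)^{ss})_\QQ$. This is a quotient of $A^*_G(V\times F)_\QQ=A^*_T(\PP(H))_\QQ$, which is finite-dimensional in each degree.
\end{proof}

\begin{proposition}\label{prop:pure}
A variety $X$ as in Theorem \ref{thm:git} is pure.
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By the slice theorem \cite{AHR}, $X$ is \'etale locally isomorphic to quotients $V\git G$ of representations of reductive groups. So we may assume that $X=V\git G$. Let $j\colon U\to X$ be the complement of the vertex $o$.

If $\phi$ is a homogeneous invariant of positive degree, then $\{\phi=1\}\subset V$ is smooth, and $\GG_m\times(\{\phi=1\}\git G)$ is an \'etale cover of $\{\phi\neq0\}\subset X$. By induction, $U$ is pure. It remains to compute $N=o^*j_*\IC_U$.

Apply Lemma \ref{lem:model} to the identity component $G^\circ$, and let $g\colon Y\to X$ be the composite with the finite map $V\git G^\circ\to X$. As $Y$ has finite quotient singularities, $\one_Y\simeq\omega_Y$. So $M=g_*\one$ has weight zero and is self-dual up to a twist. By Lemma \ref{lem:contract} we have $o^*M\simeq a_*M$. The left side has weights $\leq0$ and the right side has weights $\geq0$. Thus $o^*M$ is a Chow motive, and its total Chow group is $A^*(Y)_\QQ$. A Chow motive over $\CC$ with finite-dimensional total Chow group is a sum of Tate motives $\one\tw{-l}$ \cite{Kim}. Hence $o^*M$ is such a sum, and by duality so is $o^!M$.

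There are no nonzero morphisms $\one\tw{-l}\to\one\tw{-l'}$ for $l\neq l'$. So the cofiber $o^*j_*j^*M$ of $o^!M\to o^*M$ is a sum of objects $\one\tw{-l}$ and $\one\tw{-l}[1]$, each of which has endomorphism ring $\QQ$. By Lemma \ref{lem:summand} on $U$, the motive $N$ is a summand of this cofiber. The Krull--Schmidt theorem gives
\[
N\simeq\bigoplus_l\one\tw{-l}^{\oplus a_l}\oplus\bigoplus_l\one\tw{-l}[1]^{\oplus b_l},
\]
where $a_l=\dim H^{2l}(R(N))$ and $b_l=\dim H^{2l-1}(R(N))$.

Since $U$ is pure, $R(N)=o^*j_*j^*P$. So $H^i(R(N))$ is $H^i(o^*P)$ for $i<d$, and $H^{i+1}(o^!P)$ for $i\geq d$. By the decomposition theorem \cite{BBD}, $P$ is a summand of $R(M)$. Hence $o^*P$ and $o^!P$ have no odd cohomology. It follows that $a_l=0$ unless $2l<d$, and $b_l=0$ unless $2l>d$. By Lemma \ref{lem:field}, the first sum in $N$ lies in $\V_{m(d)}$ and the second lies in $\W_{m(d)}$. Corollary \ref{cor:deligne} now gives
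\[
o^*\IC_X=\bigoplus_{2l<d}\one\tw{-l}^{\oplus a_l},\qquad o^!\IC_X=\bigoplus_{2l>d}\one\tw{-l}^{\oplus b_l}.
\]

These formulas show that $\IC_X$ is compact of weight zero. They also show that $R(o^*\IC_X)$ is the truncation of $R(N)$ in degrees $<d$, which proves (iii). The map $\one\to o^*\IC_X$ is nonzero on realizations, so it is split injective, and this completes (i). Finally, $D$ exchanges stalk and costalk at $o$ and replaces $l$ by $d-l$. So $D(\IC_X)$ satisfies the conditions of Proposition \ref{prop:axioms}, and (ii) follows by Lemma \ref{lem:extend}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:git}}

(\ref{git:pure}) The statement on resolutions follows from Proposition \ref{prop:pure} and Lemma \ref{lem:summand}. If $X$ is complete, then $a_*\IC_X$ is the required Chow motive. By (ii) and Lemma \ref{lem:extend}, the map $\IC_X\to\omega_X$ is dual to $\one\to\IC_X$. So its cofiber $C^m_X$ has weights $\geq1$ by (i). As $\one\tw{-n}$ has weights $\leq0$, we get $\Hom(\one\tw{-n},C^m_X)=0$. This proves surjectivity.

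(\ref{git:move}) Let $\Sigma$ be the singular locus. If $n\leq m(d)$, every cycle of codimension $n$ is allowable and we apply Proposition \ref{prop:isolated}. Let $n>m(d)$. By the same proposition, every class in $\IA^n(X)_\QQ$ is the image of some $\alpha\in A^n_\cdh(X)_\QQ$. It is enough to show that this image vanishes on a neighborhood $U$ of $\Sigma$. For then it is supported on $X\smallsetminus U\subseteq X_\sm$, so it is the class of a cycle which misses $\Sigma$.

We may therefore assume that $X$, and hence $Z$, is affine. The Chern character identifies the homotopy $K$-group $KH_0(X)_\QQ$ with $A^*_\cdh(X)_\QQ$ \cite[\S14]{CD2}. Write $\alpha=\mathrm{ch}(\xi)$; then $\xi$ has rank zero. Equivariant $K$-theory of smooth varieties is homotopy invariant \cite{Tho}, so $\xi$ pulls back to $K^G_0(Z)_\QQ$. Write a nonzero multiple of this pullback as $[E]-[E']$, with $E$ and $E'$ equivariant vector bundles.

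The class $\xi$ vanishes at each point of $\Sigma$. So $E$ and $E'$ are isomorphic along the closed orbits over $\Sigma$, and by reductivity this isomorphism extends to an equivariant map $E\to E'$. The locus where this map is not an isomorphism is closed, invariant and disjoint from those orbits. Its image in $X$ is therefore closed and disjoint from $\Sigma$. After removing this image, we may assume that $\xi$ pulls back to zero in $K^G_0(Z)_\QQ$.

Embed $Z$ in a representation and apply Lemma \ref{lem:model} to $G^\circ$. The Deligne--Mumford stack $[(Z\times F)^{ss}/G^\circ]$ is proper and surjective over $X$. Resolving a finite cover of it by a scheme gives a proper surjection $g\colon Y\to X$, with $Y$ smooth, which factors through $[Z/G]$. Then $g^*\alpha=\mathrm{ch}(g^*\xi)=0$. By Lemma \ref{lem:summand}, the image of $\alpha$ in $\IA^n(X)_\QQ$ is zero. \qed

\section{The standard conjectures and further questions}\label{sec:questions}

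Corti and Hanamura observed in \cite{CH1} that the motivic decomposition theorem for a cone amounts to the Lefschetz standard conjecture for its base. We use cones in a similar way, starting from surjectivity alone.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $E$ be smooth, connected and projective of dimension $e$, with Lefschetz operator $L$ given by a very ample class. By \cite[Theorem 2.9]{Kle}, it suffices to find for each $r\geq1$ an algebraic correspondence inducing an isomorphism $H^{e+r}(E)\to H^{e-r}(E)$. We use induction on $e$.

Let $C$ be the projective cone over $E$, so that $C\smallsetminus o$ is a line bundle over $E$. Restriction to $C\smallsetminus o$ and the Gysin map of the section at infinity give maps
\[
\rho\colon\IH^j(C)\to H^j(E),\qquad\gamma\colon H^{j-2}(E)\to\IH^j(C).
\]
They satisfy $\rho\gamma=L$ and $(u,\gamma v)=\int_E\rho(u)v$, where $(\,,)$ is the intersection pairing. The map $\gamma$ is an isomorphism for $j\geq e+1$.

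Let $\alpha\in A^e(E\times C)$ be the cone over the diagonal $\Delta$, and lift it to $\tilde\alpha\in I^e(E\times C)$. By the K\"unneth formula, the class of $\tilde\alpha$ in intersection cohomology is $(1\otimes s)[\Delta]$ for a graded section $s$ of $\rho$. Pull $\tilde\alpha$ back along the two projections $E\times E\times C\to E\times C$, pair the results, and push forward to $E\times E$. The resulting algebraic cycle acts on each $H^j(E)$ as $\pm\Theta$, where $\Theta$ has degree $-2$ and is defined by
\[
\int_Eu\cdot\Theta v=(su,sv).
\]
If $\deg v\geq e+1$, write $sv=\gamma v'$. Then $\Theta v=v'$ and $Lv'=v$. So $L\Theta=\mathrm{id}$ in degrees $\geq e+1$. The pairing is graded symmetric, so taking adjoints gives $\Theta L=\mathrm{id}$ in degrees $\leq e-1$.

For $r=1$, the map $\Theta$ is the required isomorphism. For $r\geq2$, let $i\colon E'\to E$ be a smooth hyperplane section. By the weak Lefschetz theorem, the maps
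\[
i_*\colon H^{e+r-2}(E')\to H^{e+r}(E),\qquad i^*\colon H^{e-r}(E)\to H^{e-r}(E')
\]
are isomorphisms. Since $L=i_*i^*$, their inverses are $i^*\Theta$ and $\Theta i_*$, which are algebraic. Compose these inverses with the algebraic isomorphism $H^{e+r-2}(E')\to H^{e-r}(E')$ given by induction.
\end{proof}

We have proved a moving lemma only in the situation of Theorem \ref{thm:git}(\ref{git:move}). For GIT quotients it is natural to ask for more.

\begin{question}
Let $X=Z\git G$ be a quasi-projective good quotient of a smooth complex variety. Is $\IA^*(X)_\QQ$ the group of $m$-allowable cycles for the Luna stratification, modulo allowable rational equivalence?
\end{question}

The intersection motive is defined integrally, while Section \ref{sec:git} uses rational coefficients throughout.

\begin{question}
For which complex varieties is the morphism $R(\IC_X)\to P$ of \eqref{eq:real} an isomorphism with integer coefficients? For a toric variety, can its cofiber be read off from the fan?
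\end{question}

\end{document}
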